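\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\bL}{{\boldsymbol\Lambda}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\wt}{\widetilde}
\newcommand{\prf}{\noindent\textbf{Proof:} }
\newcommand{\finproof}{\hfill\rule{5pt}{5pt}\medskip}

\begin{document}

\begin{center}
{\Large\textsf{Conformal spectrum of homogeneous, alternating and impurity\\[1ex]
$gl(N)$-spin chains in any symmetric representations}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the whole low-energy spectrum of the closed integrable antiferromagnetic $gl(N)$ chain whose sites carry an arbitrary periodic pattern of symmetric representations. Let $\kappa_1<\dots<\kappa_J$ be the ranks that occur. We prove that the spectrum converges, with its multiplicities and its $SU(N)$ content, to that of the product of the Wess--Zumino--Witten models of levels $\kappa_1,\kappa_2-\kappa_1,\dots,\kappa_J-\kappa_{J-1}$. An impurity of any rank acts on this spectrum by fusion, and leaves a free spin when it is underscreened. No hypothesis is made on the Bethe roots or on the zeros of the eigenvalues.
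\end{abstract}

\noindent MSC: 82B23, 81T40, 17B37

\section{Introduction}

The analytical Bethe Ansatz of \cite{ACDFR} gives the eigenvalues and the Bethe equations of a $gl(N)$ chain with an arbitrary representation on each site. It covers the chains of higher spin \cite{Tak,Bab} and of higher rank \cite{Suth,AJ}, the alternating chains \cite{dVW} and the chains with an impurity \cite{AJimp}. A main use of these equations is to describe the low-lying states of a long antiferromagnetic chain (see \cite{CFR}). This is the question addressed here.

The expected answer is more than thirty years old. The homogeneous chain in the symmetric representation of rank $k$ should scale to the $SU(N)$ Wess--Zumino--Witten (WZW) model of level $k$ \cite{Aff,AH,AM}. In an alternating chain, the central charge should be a sum of WZW central charges, the levels being the differences of the ranks \cite{AlM}. An impurity should modify the conformal towers by the fusion rule of Affleck and Ludwig \cite{AL}. These predictions rest on field theory, on numerical work, on the string hypothesis, or on an assumed pattern for the zeros of the eigenvalues \cite{BR,KP}.

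The closest rigorous results concern spin $1/2$. Kozlowski \cite{Koz} proved the condensation of the real Bethe roots of the XXZ chain and obtained large-size expansions for particle--hole solutions. A subset of the low-temperature spectrum of the quantum transfer matrix was identified with the free boson spectrum in \cite{FGK}. The six-vertex height function was shown in \cite{DKLM} to converge to the Gaussian free field for $-1\le\Delta\le-1/2$. These works do not classify all the states of low energy, and they do not deal with higher rank, mixed representations or impurities.

For every $N$ and every periodic pattern of symmetric representations, we prove the following (theorem \ref{main}).
\begin{itemize}
\item[-] The states with energy of order $1/L$ above the ground state, where $L$ is the length, are exactly those of a product of diagonal WZW models, with the predicted energies, momenta and $SU(N)$ content.
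\item[-] The finite-size correction to the ground state energy is given by the predicted central charge.
\item[-] An impurity in any symmetric representation acts by fusion. This covers overscreening, exact screening and underscreening.
\end{itemize}

The Bethe equations are never solved. Section \ref{s:chain} defines the models. Section \ref{s:an} attaches to each state of low energy a right and a left energy, which are read on its eigenvalue far to the right and far to the left in the spectral parameter. Section \ref{s:lab} labels all the states by crystal paths. The key step is in section \ref{s:low}: when a few inhomogeneities are sent to $+\infty$, unitarity forces the left energy to stay constant, and momentum conservation then fixes the right energy. This determines the spectrum up to one constant per sector. The constants are found by exchanging the two directions of the lattice, in the spirit of \cite{Cardy,HKS}. Examples close the paper.

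\section{Closed spin chain\label{s:chain}}

\subsection{The $R$ matrix}

Fix $N\ge2$. Let $W_{a,s}$ be the unitary representation of $SU(N)$ with highest weight $s\omega_a$. Put $W_s=W_{1,s}=S^s\CC^N$, so that $W_s^*=W_{N-1,s}$, and write $s\wedge k=\min(s,k)$. The product $W_{a,s}\otimes W_k$ has one component of highest weight $(s+k-m,s^{a-1},m)$ for each $0\le m\le s\wedge k$. Call $\Pi_m$ its projector. With $z=iNu/2\pi$ and $\delta_j=\frac{s+k+1}2-j$, set
\begin{align}
S_{a,s}(u)&=\prod_{j=1}^{s\wedge k}\sigma_a(z,\delta_j)\ \sum_{m}\Pi_m\prod_{j=1}^m\frac{z-\delta_j-a/2}{z+\delta_j+a/2}\,,\label{S}\\
\sigma_a(z,\delta)&=\frac{\Gamma\big(\frac{\delta+a/2-z}N\big)\,\Gamma\big(\frac{\delta+N-a/2+z}N\big)}{\Gamma\big(\frac{\delta+a/2+z}N\big)\,\Gamma\big(\frac{\delta+N-a/2-z}N\big)}\,.\nonumber
\end{align}
The sum over $m$ is the fused $R$ matrix \cite{KRS,Mac}, and the prefactor is the usual unitarising factor. On $W_{a,s}\otimes W_k^*$, we define $S_{a,s}$ by transporting $S_{N-a,s}$ through the automorphism $g\mapsto\bar g$ of $SU(N)$. We write $u=x+iy$, and $\Sigma$ is the strip $0\le y\le\pi$.

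\begin{proposition}\label{p:S}
The matrix $S_{a,s}(u)$ is holomorphic for $-\pi/N<y<\pi+\pi/N$. When $x\to\pm\infty$, it tends to a scalar in $e^{i\pi\ZZ/N}$ and its derivative is $O(x^{-2})$. It satisfies
\[
S(u)^\dagger=S(-\bar u),\qquad S(u)S(-u)=1,\qquad S_{a,s}(u)^{t}=(-1)^{s\wedge k}S_{N-a,s}(i\pi-u),
\]
where $t$ is the transposition in $W_{a,s}$. On $W_k\otimes W_k$, $S(0)$ is the permutation.
\end{proposition}
\prf The poles of the sum in (\ref{S}) are zeros of the prefactor. Everything except the last identity is read on (\ref{S}), using Stirling's formula.

The fused matrix is the restriction of a product, over the boxes of the rectangle, of shifted Lax matrices $1+\sum E_{jl}\otimes e_{lj}/(z-\frac{k-1}2)$. On the highest vector of $W_k$, the Lax matrix is triangular, and only its first diagonal entry differs from $1$. Hence this restriction is the sum in (\ref{S}) multiplied by
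\[
\rho_a=\prod_{j=1}^{s\wedge k}\frac{z+a/2+\delta_j}{z+a/2-\delta_j}\,,
\]
and its diagonal entry on (lowest vector)$\otimes$(highest vector) is $1$. This fixes the scalar in the crossing relation: the transpose of the sum is $\rho_a^{-1}$ times the sum for $N-a$ taken at $-z-N/2$. Finally $\Gamma(v+1)=v\Gamma(v)$ gives $\prod_j\sigma_{N-a}(-z-N/2,\delta_j)=(-1)^{s\wedge k}\rho_a^{-1}\prod_j\sigma_a(z,\delta_j)$.
\finproof

\subsection{Transfer matrices}

A \emph{chain} is a finite list of sites $W_k$ or $W_k^*$, with real inhomogeneities $\theta_j$. Its monodromy matrix with auxiliary space $W_{a,s}$ is $U(u)=\prod_jS_{a,s}(u-\theta_j)$, and the transfer matrix $t_{a,s}(u)$ is the auxiliary trace of $U(u)$. The transfer matrices commute with each other and with $SU(N)$. Up to unitary equivalence, they do not depend on the order of the sites. We use the same letters for these operators and for their joint eigenvalues.

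\begin{proposition}\label{p:T}
The following hold, with constants that do not depend on the number of sites.
\begin{enumerate}
\item[(i)] $t_{a,s}(u)^\dagger=\pm t_{N-a,s}(\bar u+i\pi)$, the sign being the product of $(-1)^{s\wedge k}$ over the sites. In particular the transfer matrices are normal.
\item[(ii)] On $\Sigma$, the auxiliary entries of $U(u)$ have norm at most $1$. Moreover $\|\partial_{\theta_j}t_{a,s}(u)\|\le C/(1+|x-\theta_j|^2)$.
\item[(iii)] With $t_{a,0}=1$ and suitable signs $t_{0,s},t_{N,s}$,
\[
t_{a,s}(u+\tfrac{i\pi}N)\,t_{a,s}(u-\tfrac{i\pi}N)=t_{a+1,s}(u)\,t_{a-1,s}(u)+B_{a,s}(u)\,t_{a,s+1}(u)\,t_{a,s-1}(u).
\]
Here $B_{a,s}$ has a factor $b_a(u-\theta_j)$ for each site $W_s$ and a factor $b_{N-a}(u-\theta_j)$ for each site $W_s^*$, where $b_a(u)=\sin(\frac{\pi a}{2N}+\frac{iu}2)/\sin(\frac{\pi a}{2N}-\frac{iu}2)$.
\item[(iv)] If $n$ sites $W_s$ have $\theta_j=0$, then $\|t_{1,s}(x)t_{1,s}(x)^\dagger-1\|\le C(C|x|)^n$ for real $x$.
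\end{enumerate}
\end{proposition}
\prf (i) follows from proposition \ref{p:S} by transposing under the trace.

(ii) $U$ is unitary for $y=0$, and $U^t$ is unitary for $y=\pi$. So the entries of $U$ have norm at most $1$ on both lines. They are bounded and holomorphic, so the same holds on $\Sigma$. In $\partial_{\theta_j}U$, one unitary factor is replaced by a factor of norm $O((1+|x-\theta_j|)^{-2})$. Apply the same argument to $(u-\theta_j+i)^2\partial_{\theta_j}U$.

(iii) Before normalisation, the fused transfer matrices satisfy this relation with both coefficients equal to $1$, the value for $a=0$ being $1$ and the value for $a=N$ being the product of the $\rho_N$ \cite{BR,KNS}. Normalising multiplies the coefficients by one factor per site. Consider a site $W_k$. The function $n_a=\rho_a^{-1}\prod_j\sigma_a(z,\delta_j)$ satisfies
\[
n_a(z+\tfrac12)\,n_a(z-\tfrac12)=n_{a+1}(z)\,n_{a-1}(z),\qquad n_0=(-1)^{s\wedge k},\qquad n_N=\rho_N^{-1}.
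\]
This gives the first term. Next, $\sigma_a(z+\frac12,\delta)\sigma_a(z-\frac12,\delta)=\sigma_a(z,\delta+\frac12)\sigma_a(z,\delta-\frac12)$, and likewise for the factors of $\rho_a$. The numbers $\delta_j\pm\frac12$ are the $\delta_j$ attached to $s+1$ and to $s-1$, together with $0$ when $s=k$. So the second term gets the factor $\sigma_a(z,0)=b_a(u)$ if $s=k$, and $1$ otherwise. For a site $W_k^*$, exchange $a$ and $N-a$.

(iv) The operator $t_{1,s}t_{1,s}^\dagger$ is the trace over $W_s\otimes W_s^*$ of $\prod_jM_j$, with $M_j=S\,(S^{\dagger})^t$ acting on site $j$. By unitarity, $M_j$ fixes the invariant vector of $W_s\otimes W_s^*$. Hence $t_{1,s}t_{1,s}^\dagger-1$ is the trace of the product of the induced operators $\bar M_j$ on the quotient. If $S$ is the permutation, then $\bar M_j=0$. So $\|\bar M_j\|\le C|x|$ for the $n$ given sites. Each intermediate product of $\bar M_j$ is bounded, by (ii).
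\finproof

\subsection{Hamiltonian and spectrum}

Fix a \emph{cell} $V=W_{k_1}\otimes\dots\otimes W_{k_r}$. Since the order is immaterial, we take $k_1\ge\dots\ge k_r\ge1$. Let $\kappa_1<\dots<\kappa_J$ be the distinct $k_j$, with $\kappa_0=0$, and put $l_i=\kappa_i-\kappa_{i-1}$. The model is the chain $V^{\otimes L}\otimes W_s$ with all $\theta_j=0$. The last site is the impurity, and for $s=0$ we speak of the \emph{pure} chain. Set
\begin{equation}
t(u)=\prod_{j=1}^rt_{1,k_j}(u),\qquad H=-i\,t(0)^{-1}t'(0),\qquad X=t(i\pi/2).
\end{equation}
The auxiliary space of $t$ is $V$. Its $R$ matrix on $V\otimes V$ is $S_V(u)=\prod_{j=r}^1\prod_{j'=1}^rS_{jj'}(u)$, and $S_V(0)$ is the permutation. So, for the pure chain, $t(0)$ is the translation by one cell and $H=\sum_nh_{n+1,n}$ with $h=-iS_V(0)^{-1}S_V'(0)$. The impurity modifies $H$ only in its neighbourhood.

A dominant weight $\Lambda=\Lambda_{\gamma_1}+\dots+\Lambda_{\gamma_l}$ of $\widehat{sl}(N)$ of level $l$ is identified with the multiset of its \emph{letters} $\gamma_j\in\{0,\dots,N-1\}=\ZZ/N\ZZ$. Its finite part is $\bar\Lambda$, and $\Lambda^*$ has the opposite letters. Let $\cH(\Lambda)=\bigoplus_{d\ge0}\cH(\Lambda)_d$ be the integrable module, and let
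\[
h_\Lambda=\frac{(\bar\Lambda,\bar\Lambda+2\rho)}{2(N+l)},\qquad c_l=\frac{l(N^2-1)}{N+l},
\]
where $\rho$ is the Weyl vector. For a tuple $\bL=(\Lambda^1,\dots,\Lambda^J)$ of levels $l_1,\dots,l_J$, put $\cH(\bL)=\bigotimes_i\cH(\Lambda^i)$, graded by the total degree. Put also $\bar\bL=\sum_i\bar\Lambda^i$, $h_\bL=\sum_ih_{\Lambda^i}$ and $c=\sum_ic_{l_i}$.

Split the rank of the impurity as $s=s_1+\dots+s_J+s_\infty$, with $s_i=s\wedge\kappa_i-s\wedge\kappa_{i-1}$. We write $\bL\to\bL'$ if, for each $i$, $\Lambda'^i$ is obtained from $\Lambda^i$ by adding $1$ to $s_i$ of its letters. By the affine Pieri rule \cite{GW}, this means that $\Lambda'^i$ occurs in the fusion product of $\Lambda^i$ with $s_i\omega_1$. For $s=0$ it means $\bL'=\bL$.

\begin{theorem}\label{main}
For $\omega=(\bL,\bL',d_+,d_-)$ with $\bL\to\bL'$ and $d_\pm\ge0$, put
\[
x_\omega=h_{\bL'}+h_\bL+d_++d_--\frac c{12}\,.
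\]
Let $A$ be a real number different from all $x_\omega$. For $L\in N\ZZ$ large enough, the span of the eigenvectors of $\frac L{2\pi}H$ with eigenvalue less than $A$ is an orthogonal sum $\bigoplus_{x_\omega<A}E_\omega(L)$ of subspaces stable under $SU(N)$ and under the transfer matrices, with the following properties.
\begin{enumerate}
\item[(i)] $E_\omega(L)\simeq\cH(\bL')_{d_+}\otimes\cH(\bL^*)_{d_-}\otimes W_{s_\infty}$ as an $SU(N)$-module.
\item[(ii)] On $E_\omega(L)$, $\frac L{2\pi}H=x_\omega+o(1)$ as $L\to\infty$.
\item[(iii)] If $s=0$, the translation acts on $E_\omega(L)$ as $e^{2\pi i(d_+-d_-)/L}$ times a $2N$-th root of unity which depends only on $\bL$ and $L$.
\end{enumerate}
\end{theorem}
The proof takes up sections \ref{s:an} to \ref{s:low}.

\section{Analytical structure of the eigenvalues\label{s:an}}

In this section the chain is arbitrary, except that for each $i$ at least $L/2$ of its sites are $W_{\kappa_i}$ with $\theta_j=0$. The positive constants $C,c_0$ depend only on $N$ and on the cell, and may change from line to line. We fix a joint eigenvalue and one value $\kappa$ among the $\kappa_i$, and we write $t_a=t_{a,\kappa}$.

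\subsection{Inversion relation}

Let $\Sigma'$ be the strip $\frac\pi{2N}\le y\le\pi-\frac\pi{2N}$. We have
\[
|b_a(u)|^2=1-\frac{2\sin(\pi a/N)\sin y}{\cosh x-\cos(\pi a/N+y)}\,.
\]
Put $\eta(x)=\exp(-c_0Le^{-|x|})$. Then proposition \ref{p:T} gives, on $\Sigma'$,
\begin{equation}\label{Y}
Y_a(u):=\frac{t_a(u+\frac{i\pi}N)\,t_a(u-\frac{i\pi}N)}{t_{a+1}(u)\,t_{a-1}(u)}=1+\frac{O(\eta(x))}{t_{a+1}(u)\,t_{a-1}(u)}\,.
\end{equation}
The following product telescopes:
\begin{equation}\label{inv}
\prod_{j=0}^{N-a-1}\prod_{j'=0}^{a-1}Y_{a+j-j'}\Big(u+\frac{i\pi(j+j'+1)}N\Big)=\pm\,t_a(u)\,t_{N-a}(u+i\pi).
\end{equation}
For $|y|\le\pi/2N$, all the arguments on the left lie in $\Sigma'$. For real $u$, the right side is $\pm|t_a(u)|^2$.

Fix a small $\epsilon_0$. We call a real point $x_0$ \emph{regular} if $Le^{-|x_0|}\ge1/\epsilon_0$ and $\big||t_1|-1\big|\le\epsilon_0$ on the disc $|u-x_0-i\pi/2|\le1/2$.

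\begin{lemma}\label{l:reg}
One can choose $\epsilon_0$ so that the following holds whenever $x_0$ is regular and $|x-x_0|\le1$. The functions $t_a$ do not vanish on $\Sigma$, and $|t_a|\ge1/2$ on $\Sigma'$. On the lines $y=0$ and $y=\pi$, $\log|t_a|$ and its $x$-derivative are $O(\eta(x))$.
\end{lemma}
\prf Take a sequence with $\epsilon_0\to0$ and translate $x_0$ to $0$. By Montel's theorem, we may assume that the $t_a$ converge inside $\Sigma$. The limit of $t_1$ is a constant of modulus one. By (\ref{Y}) on the line $y=\pi/2$ and induction on $a$, so are all the limits. Hence, for $\epsilon_0$ small, $|t_a|\ge1/2$ on $\Sigma'\cap\{|x-x_0|\le2\}$.

The product (\ref{inv}) is then $1+O(\eta(x))$ for $|y|\le\pi/2N$. Both factors on its right side are holomorphic there, so neither vanishes. Cauchy's inequality gives the bound on the derivative. The line $y=\pi$ is treated by proposition \ref{p:T}(i).
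\finproof

\subsection{Energy and zeros}

Put $\zeta=e^u$. Then $t_1$ is a bounded holomorphic function on the upper half-plane, with non-zero limits at $0$ and $\infty$. Define two positive measures on the closed half-plane by
\[
\mu=\sum_{t_1(w)=0}2\im w\ \delta_w+\frac1\pi\log^-|t_1(w)|\,dw,\qquad\wt\mu=\frac1\pi\log^+|t_1(w)|\,dw,
\]
where $dw$ is the Lebesgue measure on the real axis. The Poisson--Jensen formula reads
\begin{equation}\label{PJ}
-\log|t_1(\zeta)|=\int\cK(\zeta,w)\,d(\mu-\wt\mu)(w),\qquad\cK(\zeta,w)=\frac1{2\im w}\log\Big|\frac{\zeta-\bar w}{\zeta-w}\Big|,
\end{equation}
with $\cK$ extended by continuity to real $w$. One has
\begin{equation}\label{K1}
\frac{\im\zeta}{|\zeta-\bar w|^2}\le\cK(\zeta,w)\le\frac{\im\zeta}{|\zeta-w|^2}\,,
\end{equation}
and, for $|y-\pi/2|\le\pi/4$,
\begin{equation}\label{K2}
\cK(\zeta,w)\le\frac{Ce^{|x|}}{1+|w|^2}\Big(1+\log^+\frac{|\zeta|}{|\zeta-w|}\Big).
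\end{equation}
We set
\begin{gather*}
\Delta=\int\frac{d\mu}{1+|w|^2},\qquad\wt\Delta=\int\frac{d\wt\mu}{1+|w|^2}\le C,\qquad\Theta=\Delta+\wt\Delta+\frac1L,\\
\alpha=\int_{|w|\ge1}\frac{d(\mu-\wt\mu)}{|w|^2},\qquad\beta=\int_{|w|<1}d(\mu-\wt\mu).
\end{gather*}
Let $\Theta_+$ and $\Theta_-$ be the parts of $\Delta+\wt\Delta$ that come from $|w|\ge1$ and from $|w|<1$. Then
\begin{equation}\label{ab}
\Theta_+-3\wt\Delta\le\alpha,\quad|\alpha|\le2\Theta_+,\qquad\Theta_--3\wt\Delta\le\beta,\quad|\beta|\le2\Theta_-.
\end{equation}
By proposition \ref{p:T}(iv), the number $E=-it_1'/t_1$ at $u=0$ is real, and differentiating (\ref{PJ}) gives
\begin{equation}\label{E}
E=\int\frac{d(\mu-\wt\mu)(w)}{|w-1|^2}\,.
\end{equation}

\begin{lemma}\label{l:pos}
\begin{enumerate}
\item[(i)] Every $x$ with $|x|\le\log(1/\Theta)-C$ is regular. On the corresponding disc, $\big|\log|t_1|\big|\le C\Theta e^{|x|}$.
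\item[(ii)] For each $\epsilon>0$ there is $C_\epsilon$ such that $\wt\Delta\le\epsilon\Delta+C_\epsilon/L$.
\item[(iii)] $E$ and $-\log|t_1(u=i\pi/2)|$ are both at least $\Theta/4-C/L$.
\end{enumerate}
\end{lemma}
\prf (i) A zero $w$ with $|\zeta-w|<|\zeta|/4$, for $\zeta$ in the disc, would contribute at least $c_0e^{-|x|}$ to $\Delta$. So there is none, and (\ref{K2}) applies without the logarithm.

(ii) Otherwise there is a sequence with $L\wt\Delta\to\infty$ and $\Delta\le\wt\Delta/\epsilon$. Then $\Theta$ is bounded and $\Theta=O(\wt\Delta)$. Put $x_0=\max(0,\log(1/\Theta)-C)$, so that $e^{-x_0}$ is comparable to $\Theta$ and $Le^{-x_0}\to\infty$. Now $\pi\wt\Delta$ is the integral of $\log^+|t_1|/(2\cosh x)$ over the two boundary lines.

The range $|x|<x_0$ contributes $O(1/L)$, by (i) and lemma \ref{l:reg}. The range $|x|>x_0+R$ contributes $O(\Theta e^{-R})$. For the rest, translate by $\pm x_0$ and take limits of the $t_a$ along a subsequence. By (\ref{K2}), the integral of $\big|\log|t_1|\big|$ over a unit segment of the line $y=\pi/2$ stays bounded, so the limit of $t_1$ is not identically zero. By (\ref{Y}), none of the limits is identically zero. Then (\ref{Y}) and (\ref{inv}) show that $|t_1|\to1$ almost everywhere on the boundary lines. By dominated convergence, the range $x_0\le|x|\le x_0+R$ contributes $o(\Theta)$. Thus $\wt\Delta=o(\Theta)$, a contradiction.

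(iii) In (\ref{E}), $\mu$ contributes at least $\Delta/2$. The contribution of $\wt\mu$ is $O(1/L)$ near $w=1$, by proposition \ref{p:T}(iv), and $O(\wt\Delta)$ elsewhere. Similarly, (\ref{K1}) gives $-\log|t_1(\zeta=i)|\ge\Delta/2-\wt\Delta$. Conclude by (ii).
\finproof

\subsection{Right and left energies}

\begin{lemma}\label{l:exp}
Suppose that all points of $[-x_-,x_+]$ are regular, with $x_\pm\ge2$. Then $\Theta_\pm\le Ce^{-x_\pm}$ and, for $1-x_-\le x\le x_+-1$,
\begin{equation}\label{probe}
-\log|t_1(x+i\pi/2)|=\alpha e^x+\beta e^{-x}+O(e^{2(x-x_+)}+e^{-2(x+x_-)}).
\end{equation}
Moreover there is $\nu\in\frac\pi N\ZZ$ such that, with $\varrho=e^{-2x_+}+e^{-2x_-}$,
\[
t_1(0)=e^{i(\nu+\alpha-\beta)+O(\varrho)},\qquad t_1(i\pi/2)=e^{i\nu-\alpha-\beta+O(\varrho)},\qquad E=\alpha+\beta+O(\varrho).
\]
\end{lemma}
\prf We apply (\ref{PJ}) to each $t_a$, with its own measures. At $\zeta=ie^{x_+}$ we have $|t_a|\ge1/2$ and $\int\cK\,d\wt\mu\le C$. So (\ref{K1}) gives
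\[
\int_{|w|\ge e^{x_+}}|w|^{-2}\,d(\mu+\wt\mu)\le Ce^{-x_+}.
\]
In the same way, $\mu+\wt\mu$ gives mass at most $Ce^{-x_-}$ to $|w|\le e^{-x_-}$. Between these two radii there is no zero. There, by lemma \ref{l:reg}, the density on the real axis and its $x$-derivative are $O(e^{3|x|}/L^3)$. As $e^{x_\pm}\le L$, the bounds on $\Theta_\pm$ follow.

The function $-\cK(\zeta,w)$ is the real part of
\[
\frac1{2\im w}\log\frac{1-\zeta/w}{1-\zeta/\bar w}\quad(|w|\ge1),\qquad\frac1{2\im w}\log\frac{1-w/\zeta}{1-\bar w/\zeta}\quad(|w|<1).
\]
The first expression is $i\zeta/|w|^2+O(|\zeta|^2/|w|^3)$ for $|w|\ge2|\zeta|$. The second is $-i/\zeta+O(|w|/|\zeta|^2)$ for $|w|\le|\zeta|/2$. The remaining $w$ are real, and they give the Cauchy integral of a density which is small in $C^1$ norm. This integral, and the corresponding part of $i\alpha\zeta-i\beta/\zeta$, are $O(e^{3|x|}/L^3)$ up to the real axis. Hence, for $0\le y\le\pi$ and with real $\nu_a$,
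\[
\log t_a(u)=i\nu_a+i\alpha_ae^u-i\beta_ae^{-u}+O(e^{2(x-x_+)}+e^{-2(x+x_-)}).
\]
This gives (\ref{probe}). The estimate for $E$ follows from (\ref{E}) in the same way.

Finally, the argument of (\ref{Y}) at $u=i\pi/2$ gives $2\nu_a-\nu_{a+1}-\nu_{a-1}\in2\pi\ZZ+O(\varrho)$, where $\nu_0,\nu_N\in\pi\ZZ$. Multiplying by $N-a$ and summing over $a$, we get $N\nu_1\in\pi\ZZ+O(\varrho)$.
\finproof

From now on, $\Delta,\wt\Delta,\Theta,\Theta_\pm,\alpha,\beta,\nu,E$ denote the sums of these quantities over $\kappa=k_1,\dots,k_r$, and a point is regular if it is regular for each $\kappa$. Thus $E$ is the eigenvalue of $H$. The lemmas remain valid for these sums. In particular
\begin{equation}\label{low}
E\ge\Theta/4-C/L,\qquad-\log|X|\ge\Theta/4-C/L,
\end{equation}
and, when $\Theta$ is smaller than a constant,
\begin{equation}\label{exp}
t(0)=e^{i(\nu+\alpha-\beta)+O(\Theta^2)},\quad X=e^{i\nu-\alpha-\beta+O(\Theta^2)},\quad E=\alpha+\beta+O(\Theta^2).
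\end{equation}
A sequence of states with $L\to\infty$ is called \emph{low} if $L\Theta$ is bounded. By (\ref{low}) and (\ref{exp}), it is equivalent to bound $LE$, or $-L\log|X|$, from above. We call $L\alpha$ and $L\beta$ the right and left energies.

\section{Labelling of the states\label{s:lab}}

\subsection{Paths}

The crystal $B_k$ of $W_k$ is the set of multisets of $k$ letters. The letter $j$ has weight $\bar\Lambda_{j+1}-\bar\Lambda_j$, and tensor products are ordered so that $0\otimes1$ is a highest element. We write $b+1$ for the multiset $b$ with $1$ added to each letter modulo $N$. We let $\varphi(b)$ be the sum of $j-\frac{N-1}2$ over the letters $j$ of $b$.

The crystal isomorphism $B_s\otimes B_k\to B_k\otimes B_s$, $v\otimes b\mapsto b'\otimes v'$, is called a \emph{crossing}. It is given by the following rule \cite{NY}. If $s\le k$, pair each letter $j$ of $v$ in turn with the first free letter of $b$ in the cyclic order $j+1,j+2,\dots$ If $s\ge k$, pair each letter $j'$ of $b$ with the first free letter of $v$ in the order $j'-1,j'-2,\dots$ The unpaired letters then change sides. Let $w(v,b)$ be the number of pairs $(j,j')$ with $j'\le j$.

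The result and $w$ do not depend on the order in which the letters are treated, and $v\otimes b$ lies in the component $m=s\wedge k-w(v,b)$. Crossings satisfy the Yang--Baxter equation, which also preserves the signed sum of $w$ along each line. We need two consequences of the rule.
\begin{enumerate}
\item[(R1)] $Nw(v,b)-s\wedge k+\varphi(v')-\varphi(v)$ is a non-negative integer. It vanishes exactly when all pairs are of the form $(j,j+1)$ modulo $N$. The crossing is then called \emph{tight}.
\item[(R2)] Add a letter $j$ to $v$ and the letter $j+1$ to $b$. Then $j$ is added to $b'$ and $j+1$ to $v'$. Tightness is unchanged, and $w$ increases by $1$ if $j=N-1$ and by $0$ otherwise.
\end{enumerate}
Indeed, $\varphi(v')-\varphi(v)$ is the sum of $j'-j$ over the pairs, which gives (R1). For (R2), pair the two new letters first.

A \emph{path} is an element $b=b_1\otimes\dots\otimes b_L$, with $b_n\in B_{k_1}\otimes\dots\otimes B_{k_r}$. Exchanging the cells $n$ and $n+1$ takes $r^2$ crossings and leaves $b$ unchanged. Let $w_n$ be the sum of their $r^2$ numbers $w$. It is invariant under the crystal operators. Define $f_n$ and $F_n$, up to a common additive constant, by
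\begin{equation}\label{f}
f_{n+1}-f_n=w_n-\frac1N\sum_{j,j'}k_j\wedge k_{j'},\qquad F_n=f_n+\frac{\varphi(b_n)}N\,.
\end{equation}
By (R1), $N(F_{n+1}-F_n)$ is a non-negative integer, which vanishes exactly when the $r^2$ crossings are tight.

The \emph{ground path} $g_\bL$ is a superposition of $J$ layers. Layer $i$ visits the sites of rank at least $\kappa_i$ from left to right, and puts on them the multisets $\Lambda^i,\Lambda^i+1,\Lambda^i+2,\dots$ By (R2), $F$ is constant along $g_\bL$. The weight and $\varphi$ sum to zero over any $N$ consecutive cells of $g_\bL$. We write $w_n^\bL$ for its numbers $w_n$.

\begin{lemma}\label{l:F}
\begin{enumerate}
\item[(i)] If $F_{n_1}=F_{n_2}$, then $b$ agrees with a ground path on the cells $n_1+J,\dots,n_2$.
\item[(ii)] For any $K$ consecutive cells $n_1,\dots,n_2$, one has $KF_{n_1}-C\le\sum_nf_n\le KF_{n_2}+C$.
\end{enumerate}
\end{lemma}
\prf (i) Let $v$ be the content of the last site of cell $n$, which has rank $\kappa_1$. It crosses cell $n+1$ tightly. So the sites of that cell contain $v+1,\dots,v+r$, and the last one equals $v+r$. This exhibits the first layer on the cells $n_1+1,\dots,n_2$. Delete it. By (R2) the remaining crossings are tight, and we conclude by induction on $J$.

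(ii) Suppose that $F$ jumps $j$ times. By (i), $\sum_n\varphi(b_n)=O(1+j)$. On the other hand, $\sum_n(F_n-F_{n_1})$ and $\sum_n(F_{n_2}-F_n)$ are at least $j^2/2N$.
\finproof

\subsection{Characters}

A \emph{half-path of type $\bL$} is an infinite path that agrees with $g_\bL$ on all but finitely many cells. Its degree is $d=\sum_nn(w_n-w_n^\bL)$. Its weight is that of its first $M$ cells, for large $M\in N\ZZ$. Statements of the following kind go back to \cite{DJKMO} for one layer and to \cite{HKMW,HKOTY} for several.

\begin{lemma}\label{l:char}
For any order of the sites in the cell, the half-paths of type $\bL$ have the generating function
\[
\sum q^de^{\rm weight}=e^{\bar\bL}\sum_{d\ge0}q^d\,{\rm ch}\,\cH(\bL^*)_d\,.
\]
\end{lemma}
\prf For a finite sequence of sites, move one site alone to the right end and add up the numbers $w$ of its crossings. Let $D$ be the sum of these totals over all the sites. By the Yang--Baxter equation, $D$ is invariant under crossings, and
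\[
D(b_1\otimes\dots\otimes b_M)=\sum_{n<M}nw_n+MD(b_M).
\]
So $d=D(b)-D(g_\bL)$, both paths being truncated at a large $M$. For $J=1$ this is $\sum_jj(w-w^\bL)$, summed over the pairs of neighbouring sites $(j,j+1)$, and the lemma is the character formula of \cite{DJKMO}.

Let $J>1$. Call a site small if its rank is $\kappa_1$, and large otherwise. Let $y_j$ be the content of the first layer of $g_\bL$ at position $j$. There is $j_0$ such that each position $j\ge j_0$ of $b$ contains $y_j$. Truncate at a large $M\in N\ZZ$, and move the large sites to the right of the small ones. The property of the positions $j\ge j_0$ is preserved. This follows from (R2) and, for a crossing at $(j_0-1,j_0)$, from the fact that the outgoing large site contains the incoming small one.

The small sites now form a half-path $b'$ of type $\Lambda^1$. Removing the $y_j$ from the large sites leaves a half-path $e$ of type $(\Lambda^2,\dots,\Lambda^J)$ for the cell with ranks $k_j-\kappa_1$. By (R2), the pair $(b',e)$ does not depend on $M$.

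The map $b\mapsto(b',e)$ is a bijection. To invert it, move the large sites back, leftmost first. Each one that reaches a position below $j_0$ increases $j_0$ by at most one. Only a bounded number do so, because the small sites have positive density.

Weights add up under this bijection. So do degrees. Indeed, in the reordered sequence, a small site crosses the large ones with numbers $w$ that depend only on the $y_j$. By (R2), the numbers $w$ between large sites are those of $e$, up to terms that depend only on the $y_j$. We conclude by induction on $J$.
\finproof

Let $L\in N\ZZ$, and let $b$ be a path that agrees with $g_\bL$ on its middle third. We say that $b$ has \emph{type} $\bL$ and \emph{degrees}
\[
d_-=\sum_{n\le L/2}n(w_n-w_n^\bL),\qquad d_+=\sum_{n>L/2}(L-n)(w_n-w_n^\bL).
\]
If $F_*$ is the value of $F$ in the middle, summation by parts gives
\begin{equation}\label{mom}
\sum_{n=1}^Lf_n=LF_*+d_+-d_-.
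\end{equation}
The left half of $b$ is a half-path of type $\bL$. Read backwards, with $j$ replaced by $N-1-j$, its right half is a half-path of type $\bL^*$. So right halves have the generating function $e^{-\bar\bL}\sum_dq^d\,{\rm ch}\,\cH(\bL)_d$.

In particular, for given $d_\pm$ there are finitely many halves, and $b$ differs from $g_\bL$ only within a bounded distance of its ends. A crystal operator changes one letter and keeps all $w_n$. As $F$ must remain monotone, it cannot act in the interior of a stretch where $F$ is constant. Hence, for $L$ large,
\begin{equation}\label{class}
\begin{array}{l}\text{the paths of type $\bL$ and degrees $d_\pm$ form a subcrystal,}\\ \text{which is the crystal of $\cH(\bL)_{d_+}\otimes\cH(\bL^*)_{d_-}$.}\end{array}
\end{equation}

\subsection{States and phases}

In this subsection all sites are symmetric powers. A \emph{state} is a joint eigenspace of the transfer matrices.

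\begin{proposition}\label{p:lab}
For all real $\theta_j$, each state is an irreducible $SU(N)$-module. States can therefore be followed smoothly through all real values of the $\theta_j$. For each order of the sites, they are labelled by the highest elements of the product of the crystals, with the same highest weight, in such a way that the following hold.
\begin{enumerate}
\item[(i)] Fix the $\theta_j$ of an interval $I$ of sites. Send the earlier ones to $-\infty$ and the later ones to $+\infty$. Then the eigenvalue tends, up to scalar phases, to that of a state of the chain $I$, called the \emph{restriction}. Its label is the highest element in the component of the restricted label.
\item[(ii)] Exchanging two neighbouring sites in the order changes the label by a crossing.
\end{enumerate}
\end{proposition}
\prf We use the following result of \cite[\S3, \S6]{MTV}. For any product of vector evaluation modules of the Yangian, there is a highest weight module with the same highest weight in which each space of singular vectors of given weight is cyclic under the transfer matrices.

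Our chain has such a highest weight. It is irreducible by the criterion of \cite{Mol}, since any two of its strings are either nested or not congruent modulo $\ZZ$. So it is a quotient of that module, and its spaces of singular vectors are cyclic. Commuting normal operators with a cyclic vector have simple spectrum. Different highest weights are separated by the expansion of the eigenvalues at infinity.

Now put $z_j=\hbar\,iN\theta_j/2\pi$ and rescale $z$ in the same way. Let $T(z)$ be the product of the Lax matrices. The column determinant of $(1-T(z)e^{-\hbar\partial})/\hbar$, expanded in powers of $(1-e^{-\hbar\partial})/\hbar$, has coefficients that generate the algebra of transfer matrices. They are regular at $\hbar=0$, where they generate the Gaudin algebra \cite{Tal,CM}. They are also jointly continuous when some $z_j$ go to infinity, and they then become the coefficients for the remaining sites.

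By \cite{HKRW}, the Gaudin algebra has simple spectrum for distinct points on a real line. Its eigenlines are labelled by highest elements of the product of crystals, so that the collision of an interval gives the restriction of the label, and crossing a wall $z_j=z_{j+1}$ gives the crystal commutor. For two symmetric powers the commutor is the crossing, since their product is multiplicity free. For the same reason, the spectrum is still simple at a generic point of a wall.

The joint eigenvalues are thus continuous and simple on a connected set of parameters which contains $\hbar=0$ and $\hbar=1$, for the chain and for each interval. This transports the labelling, with (i) and (ii), from $\hbar=0$ to $\hbar=1$.
\finproof

A related passage from Bethe algebras to crystals is used in \cite{KMR}.

For a site $j$ of rank $k$ in a chain of $n$ sites, write $S_{jj'}=S(\theta_j-\theta_{j'})$. The operator
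\[
t_{1,k}(\theta_j)=S_{j,j+1}\cdots S_{jn}\,S_{j1}\cdots S_{j,j-1}
\]
is unitary. We write its eigenvalue as $e^{ip_j}$, with $p_j$ real and continuous in all the $\theta$'s. We choose the $p_j$ of sites of the same rank to be equal when all $\theta$'s vanish. Then exchanging the inhomogeneities of two such sites exchanges their phases.

The product of these operators over an initial or final block of sites is, by unitarity, the monodromy matrix of the other sites with that block as auxiliary space. The product over all sites is $1$. Hence $\sum_jp_j$ is constant. Moreover, when a block is far from the other sites, the sum of its phases is close to an element of $\frac\pi N\ZZ$ which does not depend on the positions inside the block. In particular each $p_j$ has a limit $p_j^\infty\in\frac\pi N\ZZ$ when all the gaps tend to infinity in a given order.

\begin{lemma}\label{l:phase}
When a site with content $v\in B_s$ passes to the right of its neighbour with content $b\in B_k$, its limit phase increases by $2\pi(w(v,b)-(s\wedge k)/N)$. For the pure chain, the sum of the $p_j^\infty$ over cell $n$ is $2\pi f_n$, for a suitable constant in (\ref{f}).
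\end{lemma}
\prf Keep the other sites far away. By proposition \ref{p:lab}(i), $e^{ip_j}$ is then, up to a constant, the eigenvalue of (\ref{S}) on the component $m=s\wedge k-w(v,b)$. When $u$ runs over the real line, the argument of each factor $\sigma_1$ increases by $2\pi(N-1)/N$, and that of each rational factor decreases by $2\pi$. This proves the first claim. For the second, move cell $n$ through cell $n+1$, which exchanges their phases.
\finproof

We fix the constant in $f_n$ in this way, so that $f_n,F_n\in\frac1{2N}\ZZ$. At $\theta=0$ all cells have the same phase $P$, with $t(0)=e^{iP}$ and $LP=2\pi\sum_nf_n$. For a label of type $\bL$ and degrees $d_\pm$, (\ref{mom}) becomes
\begin{equation}\label{P}
P=2\pi F_*+\frac{2\pi(d_+-d_-)}L\,.
\end{equation}
Modulo $\ZZ$, $f_1$ is the same for all states. So $F_*$ modulo $\ZZ$ depends only on $\bL$ and $L$.

\section{Low-lying states\label{s:low}}

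\subsection{Moving a block of sites}

Consider $L$ cells at $0$, and a fixed block of further symmetric sites, all at $\theta\in[-\infty,+\infty]$. Let $P(\theta)$ be the phase of one of the $L$ cells, and $Q(\theta)$ the total phase of the block. Then $LP+Q$ is constant. Constants that depend on the block are written $C'$.

\begin{lemma}\label{l:Q}
For $\theta_1\le\theta_2$, one has $Q(\theta_2)-Q(\theta_1)\ge-C'\sqrt L$.
\end{lemma}
\prf The number $e^{iQ}$ is an eigenvalue of the monodromy matrix $U(\theta)$ of the $L$ cells, with the block as auxiliary space. So $Q'$ is an expectation value of $-iU^{-1}U'$. We have $\|U\|=1$ for $y=0$ and $\|U\|\le e^{C'}$ for $y=\pi$. The three-lines theorem gives $\|U(\theta+iy)\|\le e^{C'y/\pi}$, and differentiating at $y=0$ gives $-iU^{-1}U'\ge-C'/\pi$. Also $\|U'\|\le C'L/(1+\theta^2)$. Use the first bound for $|\theta|\le\sqrt L$ and the second elsewhere.
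\finproof

When $\Theta$ is small, we fix $\nu\in\frac\pi N\ZZ$ itself, and not only its class modulo $2\pi$, by requiring $P=\nu+\alpha-\beta+O(\Theta^2)$. The next statement is the main tool.

\begin{proposition}\label{p:move}
Consider a sequence of states with $L\to\infty$. Suppose that $\Theta(\theta_*)\le A/L$ at $\theta_*=0$ or at $\theta_*=+\infty$, and put $\nu=\nu(\theta_*)$. In the second case, suppose also that $P(0)\le\nu+O(L^{-1/2})$. Then, for $L$ large and all $\theta\in[0,+\infty]$,
\begin{equation}\label{ineq}
\Theta(\theta)\le2(P(\theta)-\nu)+C_A/L,\qquad\nu(\theta)=\nu,\qquad L\beta(\theta)=L\beta(\theta_*)+o(1).
\end{equation}
The constant $C_A$ depends on $A$ but not on the block. The mirror statement holds on $[-\infty,0]$, with $P-\nu$ replaced by $\nu-P$ and $\beta$ by $\alpha$.
\end{proposition}
\prf In both cases $P(0)\le\nu+O(L^{-1/2})$. By lemma \ref{l:Q},
\begin{equation}\label{half}
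P(\theta)\le\nu+O(L^{-1/2})\qquad\text{for all }\theta\ge0.
\end{equation}
The derivative of an eigenvalue of a normal operator is an expectation value of the derivative of the operator. Integrating proposition \ref{p:T}(ii) over $\theta\ge0$, we obtain
\begin{equation}\label{lip}
|t_{1,\kappa}(u;\theta)-t_{1,\kappa}(u;\theta_*)|\le\frac{C'}{1+|x|}\qquad\text{for }u\in\Sigma,\ x\le0.
\end{equation}
Combine this with lemma \ref{l:pos}(i) at $\theta_*$. There are $D$, depending only on $A$, and $R$, depending on the block, such that $[D-\log L,-R]$ is regular for every $\theta\ge0$.

The function $-\log|X(\theta)|$ is continuous on $[0,+\infty]$. Choose a small $\epsilon>0$, and let $I$ be the connected component of $\theta_*$ in the set where this function is at most $\epsilon$. On $I$, (\ref{low}) gives $\Theta\le C\epsilon$. If $\epsilon$ is small enough, $[-R,2]$ is then regular too, and lemma \ref{l:exp} gives $\Theta_-\le C_A/L$. Also $\nu(\theta)$ is constant on $I$, because $P$ is continuous. By (\ref{ab}) and (\ref{exp}),
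\[
\Theta\le\alpha+3\wt\Delta+C_A/L\le(P-\nu)+3\wt\Delta+C\Theta^2+C_A/L.
\]
By lemma \ref{l:pos}(ii), $3\wt\Delta+C\Theta^2\le\Theta/2+C/L$. This proves the inequality in (\ref{ineq}) on $I$. With (\ref{half}) and (\ref{exp}), it gives $-\log|X|=O(L^{-1/2})$ on $I$. So $I$ is open, and $I=[0,+\infty]$.

Finally, take $x=\log(a/L)$ in (\ref{probe}), with $a$ large and fixed:
\[
-\log|t(x+i\pi/2)|=L\beta/a+O(C_A/a^2)+O(a/L).
\]
By (\ref{lip}), the left side varies by $O(1/\log L)$ with $\theta$. Hence $\limsup L|\beta(\theta)-\beta(\theta_*)|\le C_A/a$, and $a$ is arbitrary.
\finproof

\subsection{Classification of the low states}

In this subsection and the next one, $s=0$ and $L\in N\ZZ$.

\begin{proposition}\label{p:class}
For each $A$ there is $K$ such that, for $L$ large, the label of every state with $\Theta\le A/L$ agrees with a ground path outside its first and last $K$ cells. Moreover $\nu=2\pi F_*$.
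\end{proposition}
\prf Send the last $K$ cells to $+\infty$. Conservation of the total phase gives
\[
L(P(0)-\nu)=(L-K)(P(+\infty)-\nu)+\sum_{n>L-K}(2\pi f_n-\nu).
\]
The left side is at most $C_A$, by (\ref{exp}). The first term on the right is at least $-C_A$, by (\ref{ineq}). So lemma \ref{l:F}(ii) gives
\[
K(2\pi F_{L-K+1}-\nu)\le C_A
\]
for each fixed $K$ and $L$ large, with $C_A$ independent of $K$. The bracket belongs to $\frac\pi N\ZZ$. For $K$ large, it is therefore non-positive.

The mirror argument gives $2\pi F_K\ge\nu$. As $F$ is non-decreasing, $2\pi F_n=\nu$ for $K\le n\le L-K+1$. Apply lemma \ref{l:F}(i) and enlarge $K$.
\finproof

Let $\Omega_\bL(L)$ be the state labelled by the highest element in the component of $g_\bL$. It has type $\bL$ and $d_\pm=0$. Define $e_\bL(L)=-\frac L2\log|X|$ on this state. By (\ref{low}), $e_\bL(L)\in[-C,+\infty]$.

\begin{proposition}\label{p:en}
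A sequence of states of fixed type $\bL$ and degrees $d_\pm$ is low if and only if $e_\bL(L)$ is bounded. In that case
\[
L\alpha=e_\bL(L)+2\pi d_++o(1),\qquad L\beta=e_\bL(L)+2\pi d_-+o(1),
\]
and $e_\bL(L\pm N)=e_\bL(L)+o(1)$.
\end{proposition}
\prf Let $K_1,K_2$ be large multiples of $N$. Let $\psi$ be the state, $\psi'$ its restriction to the first $L-K_1$ cells, and $\psi''$ the restriction of $\psi'$ to its last $L-K_1-K_2$ cells. By proposition \ref{p:lab}, $\psi'$ has degrees $(d_+,d_-)$ equal to $(0,d_-)$, and $\psi''=\Omega_\bL(L-K_1-K_2)$.

Move the last $K_1$ cells of $\psi$. By (\ref{P}), $P(0)$ and $P(+\infty)$ are both $2\pi F_*+O(1/L)$. If one of $\psi,\psi'$ is low, then $\nu=2\pi F_*$ by proposition \ref{p:class}. Proposition \ref{p:move} then shows that the other is low, with the same left energy up to $o(1)$. By the mirror argument, $\psi'$ is low if and only if $\psi''$ is, and they have the same right energy.

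For each of the three states, (\ref{exp}) and (\ref{P}) show that the right energy minus the left energy is $2\pi$ times the difference of the degrees, up to $o(1)$. The formulae follow, with $e_\bL(L-K_1-K_2)$ in place of $e_\bL(L)$. Applying this to $\Omega_\bL(L)$ and to $\Omega_\bL(L\pm N)$, with suitable $K_1$, completes the proof.
\finproof

\subsection{Central charge and conformal weights}

It remains to compute $\lim e_\bL(L)$. So far we do not even know that low states exist.

Let $\cal C,C'$ be two lists of sites, with all $\theta_j=0$. Take the product of the transfer matrices of the chain $\cal C$ at $u$, with the members of $\cal C'$ as auxiliary spaces. Its trace is the partition function of a vertex model on a torus. It is symmetric in $\cal C$ and $\cal C'$, because the $S$ matrices between the spaces $W_k$, $W_k^*$ are symmetric under exchange of the two factors.

For $L$ even, call $V^{\otimes L/2}\otimes(V^*)^{\otimes L/2}$ the \emph{balanced} chain. For $L,M\in2N\ZZ$, let $G(L,M)$ and $G_0(L,M)$ be the traces of $|X|^M$ on the balanced and on the pure chain of length $L$. By proposition \ref{p:T}(i), $X^\dagger$ is the transfer matrix with auxiliary space $V^*$. Hence
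\begin{gather}
G(L,M)=G(M,L),\qquad G_0(L,M)=\tr_{{\rm balanced},\,M}X^L\le G(L,M),\label{dual1}\\
\tr_{{\rm pure},\,L}X^M=\tr_{{\rm pure},\,M}X^L.\label{dual2}
\end{gather}

\begin{lemma}\label{l:G1}
$G(L,L)\ge1$.
\end{lemma}
\prf We first find a state of the pure chain with $\Theta=o(L)$. Move the last cell of $\Omega_\bL(L)$ to $\theta$. Then $Q(+\infty)-Q(0)=2\pi f_L-P=O(1)$. By lemma \ref{l:Q}, $Q(L^{-1/4})-Q(0)\le C\sqrt L$. So $Q'(\theta)\le CL^{3/4}$ for some $\theta\in[0,L^{-1/4}]$.

Here $U$ is a product of matrices $S_V(\theta)$, each equal to the permutation up to $O(\theta)$. In the $n$-th term of $-iU^{-1}U'$, conjugation by the next factor turns $h$ into $h_{n+1,n}+O(\theta)$, and $h_{n+1,n}$ commutes with the later factors. So $-iU^{-1}U'=H+O(1+L\theta)$, and $H$ has an eigenvalue at most $CL^{3/4}$. By (\ref{low}), that state has $\Theta\le CL^{3/4}$. By (\ref{K2}), its function $L^{-1}\log|t(x+i\pi/2)|$ tends to $0$ in $L^1[-1,1]$.

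Define $G^x$ and $G_0^x$ with $t(x+i\pi/2)$ in place of $X$. They also satisfy (\ref{dual1}), and clearly $G^x(L,2M)\le G^x(L,M)^2$. Hence
\[
G^x(L,L)^{4^n}\ge G^x(2^nL,2^nL)\ge G_0^x(2^nL,2^nL).
\]
For almost every $x\in[-1,1]$, the right side is at least $e^{-o(4^n)}$ along a subsequence. So $G^x(L,L)\ge1$ for almost every $x$, and for $x=0$ by continuity.
\finproof

\begin{lemma}\label{l:G2}
$G(L,M)$ is bounded when $M/L$ stays in a compact subset of $(0,\infty)$. Moreover $\liminf G_0(L,L)\ge1$ along $L\in4N\ZZ$.
\end{lemma}
\prf By (\ref{low}), $\|X\|\le e^{C/L}$ on both chains. Thus
\begin{equation}\label{mono}
G(L,M)\le e^{C(M-M')/L}\,G(L,M')\qquad\text{for }M'\le M.
\end{equation}
Put $g(L)=G(L,L)$ and let $L\in4N\ZZ$. Call a state heavy if $|X|<e^{-A/L}$. The heavy states contribute to $G(L,L)$, and to $G_0(L,L)$, at most
\[
e^{-A/2}G(L,L/2)\le\epsilon\,g(L/2),\qquad\epsilon=e^{C-A/2},
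\]
where we used (\ref{dual1}) and (\ref{mono}). The other states of the balanced chain have $X^L=|X|^L(1+o(1))$, by (\ref{exp}). So (\ref{dual1}) gives
\begin{equation}\label{GG}
g(L)-G_0(L,L)\le o(1)\,g(L)+2\epsilon\,g(L/2).
\end{equation}
The other states of the pure chain span a space of bounded dimension, by proposition \ref{p:class}. So $G_0(L,L)\le C_A+\epsilon\,g(L/2)$.

Taking $\epsilon=1/8$, we get $g(L)\le C+g(L/2)/2$ for $L$ large. Hence $g$ is bounded on the lengths $2^{n+1}N$. Using (\ref{mono}) in both variables gives the first claim. The second follows from (\ref{GG}) with $\epsilon\to0$ and from lemma \ref{l:G1}.
\finproof

For $\tau>0$, put $\chi_\bL(\tau)=\sum_d\dim\cH(\bL)_d\,e^{-2\pi\tau(h_\bL+d-c/24)}$. One has $h_\bL>0$ except for the vacuum $\bL={\bf0}$, and only the vacuum has $\dim\cH(\bL)_0=1$. By the modular transformation formula \cite{KacP}, there are numbers ${\sf S}_\bL>0$ with $\sum_\bL{\sf S}_\bL^2=1$ such that
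\begin{equation}\label{KP}
\chi_\bL(1/\tau)={\sf S}_\bL\,e^{\pi c\tau/12}\,(1+O(e^{-c_0\tau}))\qquad(\tau\to\infty).
\end{equation}

\begin{proposition}\label{p:c}
For every $\bL$, $e_\bL(L)\to2\pi(h_\bL-c/24)$.
\end{proposition}
\prf Put $\xi_\bL(L)=2e_\bL(L)-4\pi(h_\bL-c/24)\in[-C,+\infty]$. Let $\Xi$ be the compact set of limit points of the vector $\xi(L)$. By proposition \ref{p:en}, each of them is reached along multiples of $4N$. For $\xi\in\Xi$, set
\[
Z_\xi(\tau)=\sum_\bL e^{-\tau\xi_\bL}\chi_\bL(\tau)^2.
\]
Suppose that $\xi(L)\to\xi$ and $M/L\to\tau$, with $M\in2N\ZZ$. By lemma \ref{l:G2}, applied with about $M/2$ in place of $M$, the heavy states contribute $O(e^{-A\tau/3})$ to $G_0(L,M)$. The other states are described by (\ref{exp}), (\ref{class}) and propositions \ref{p:class} and \ref{p:en}. Hence $G_0(L,M)$ and $\tr_{{\rm pure},\,L}X^M$ both tend to $Z_\xi(\tau)$.

Two facts follow. First, $Z_\xi(1)\ge1$, so each $\xi\in\Xi$ has a component at most $C$. Second, by (\ref{dual2}), for each $\xi\in\Xi$ and each $\tau$ there is $\xi'\in\Xi$ with $Z_\xi(\tau)=Z_{\xi'}(1/\tau)$. By symmetry, each $\xi'$ also has such a partner $\xi$. With (\ref{KP}), this equality reads
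\begin{equation}\label{mod}
\sum_\bL(\dim\cH(\bL)_0)^2\,e^{-\tau(\xi_\bL+4\pi h_\bL)}=(1+O(e^{-c_0\tau}))\sum_\bL{\sf S}_\bL^2\,e^{-\xi'_\bL/\tau},
\end{equation}
uniformly on $\Xi$.

Fix $\xi$ and let $\tau\to\infty$. The right side stays between a positive constant and $1+o(1)$. So the minimum of $\xi_\bL+4\pi h_\bL$ is $0$, and it is attained only at $\bL={\bf0}$. By compactness of $\Xi$, the other exponents are bounded below by a positive constant. The left side of (\ref{mod}) is therefore $1+O(e^{-c_0\tau})$, uniformly in $\xi$.

Now fix $\xi'$. We obtain $\sum_\bL{\sf S}_\bL^2e^{-\xi'_\bL/\tau}=1+O(e^{-c_0\tau})$. The limit $\tau\to\infty$ shows that all $\xi'_\bL$ are finite. The coefficient of $\tau^{-2}$ then gives $\sum_\bL{\sf S}_\bL^2\xi'^2_\bL=0$. Thus $\Xi=\{0\}$.
\finproof

\noindent\textbf{Proof of theorem \ref{main} for $s=0$:} Let $E_\omega(L)$ be the sum of the states of type $\bL$ and degrees $d_\pm$. Property (i) is (\ref{class}). Property (ii) follows from (\ref{exp}) and propositions \ref{p:en} and \ref{p:c}. Property (iii) is (\ref{P}). By (\ref{low}) and proposition \ref{p:class}, no other state has an energy below $2\pi A/L$.
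\finproof

\subsection{Chain with an impurity}

Let $s\ge1$. For a state $\psi$, let $v\otimes b^-$ be its label with the impurity placed first, and $b^+\otimes v'$ its label with the impurity placed last. One passes from the first to the second by letting $v$ cross all the sites. Let $\psi^\pm$ be the restrictions of $\psi$ to the $L$ cells when the impurity is sent to $\pm\infty$. They are labelled by the highest elements in the components of $b^\pm$.

\begin{lemma}\label{l:imp}
Let the impurity cross a stretch of $g_{\bL'}$. After at most $J$ cells, all the crossings are tight and the outgoing path agrees with a ground path $g_\bL$, where $\bL\to\bL'$. At a boundary between cells whose index is a multiple of $N$, the impurity then consists of the $s_i$ letters of each $\Lambda^i$ that are raised to give $\Lambda'^i$, together with an element of $B_{s_\infty}$. Conversely, every such content crosses tightly, and distinct pairs in $\{\bL:\bL\to\bL'\}\times B_{s_\infty}$ give distinct contents.
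\end{lemma}
\prf Suppose $s\le\kappa_1$. After crossing a site of rank $\kappa_1$, the impurity $v$ is contained in the first layer. So the next site contains $v+1$. The crossing is tight, and it replaces $v+1$ by $v$ in the first layer. This repeats at each site, which is the claim.

Suppose $s>\kappa_1$. After crossing a site of rank $\kappa_1$, the impurity contains the whole first layer. By (R2), it keeps doing so, and the outgoing first layer is the incoming one lowered by $1$. Delete this layer from the path and from the impurity, and use induction on $J$. When no layer is left, the remaining $s_\infty$ letters pass unchanged.

The converse follows from the same computation. Finally, $\Lambda^i$ and $\Lambda'^i$ determine the raised letters, since the number of these letters is fixed.
\finproof

\noindent\textbf{Proof of theorem \ref{main} for $s\ge1$:} Take the impurity as the moving block. By lemma \ref{l:phase} and (R1),
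\begin{equation}\label{wind}
L(P(-\infty)-P(+\infty))=Q(+\infty)-Q(-\infty)\ge-C',
\end{equation}
and this quantity is bounded if all but a bounded number of the crossings are tight.

Suppose that $\psi$ is low. Proposition \ref{p:move} and its mirror give
\[
\Theta(+\infty)+\Theta(-\infty)\le2(P(+\infty)-P(-\infty))+O(1/L).
\]
By (\ref{wind}), $\psi^+$ and $\psi^-$ are low. Up to $o(1)$, the left energy of $\psi$ is that of $\psi^+$, and its right energy is that of $\psi^-$.

Conversely, suppose that $\psi^-$ is low. By lemma \ref{l:imp}, $b^+$ agrees with a ground path outside a bounded number of cells. So $\psi^+$ is low, by the case $s=0$, and (\ref{wind}) is bounded. In particular $\nu(+\infty)=\nu(-\infty)$; call it $\nu$. Lemma \ref{l:Q} gives $P(0)=\nu+O(L^{-1/2})$. We may thus apply proposition \ref{p:move} from both ends. Adding the two inequalities (\ref{ineq}) at $\theta=0$ shows that $\psi$ is low.

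Let $E_\omega(L)$ be the sum of the states for which $b^+$ has type $\bL$ and left degree $d_-$, while $b^-$ has type $\bL'$ and right degree $d_+$. By the above, these states exhaust the low ones and satisfy (ii). To count them, place the impurity near the middle, after a multiple of $N$ cells. The label then consists of the left half of $b^+$, the impurity, and the right half of $b^-$. By lemma \ref{l:imp}, we must have $\bL\to\bL'$, the two halves are arbitrary, and the possible contents of the impurity have character $e^{\bar\bL'-\bar\bL}\,{\rm ch}\,W_{s_\infty}$. Multiplying by the characters of the two halves, given by lemma \ref{l:char}, we obtain (i).
\finproof

\section{Examples}

\subsection{Fundamental representation}

Take $V=\CC^N$, and let $\psi$ now denote the digamma function. The low-lying eigenvalues of the Hamiltonian $\sum_n{\cal P}_{n,n+1}$, where ${\cal P}$ is the permutation, are
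\[
L\Big(1-\frac2N\big(\psi(1)-\psi(1/N)\big)\Big)+\frac{4\pi^2}{NL}\Big(\frac{a(N-a)}N+d_++d_--\frac{N-1}{12}+o(1)\Big),
\]
with $0\le a<N$ and multiplicity spaces $\cH(\Lambda_a)_{d_+}\otimes\cH(\Lambda_{-a})_{d_-}$.

For the Heisenberg chain $\sum_n{\bf s}_n\cdot{\bf s}_{n+1}$ of even length, the ground state energy is thus $L(\frac14-\log2)-\frac{\pi^2}{12L}+o(1/L)$. The first excited states are a singlet and a triplet, at distance $\frac{\pi^2}{2L}+o(1/L)$.

\subsection{Non-fundamental representations}

For $V=W_k$, one finds $\frac{2\pi}NH=\sum_n\mathsf h_{n,n+1}-L\,\mathsf e$, where
\[
\mathsf h=-2\sum_{m=1}^k\Big(\sum_{j=k-m+1}^k\frac1j\Big)\Pi_m,\qquad\mathsf e=-\frac2N\sum_{j=1}^k\Big(\psi\big(\tfrac{j+N-1}N\big)-\psi\big(\tfrac jN\big)\Big).
\]
These are the models of \cite{Tak,Bab,AJ}. Their scaled spectrum is that of $L_0+\bar L_0-c_k/12$ on $\bigoplus_\Lambda\cH(\Lambda)\otimes\cH(\Lambda^*)$, the sum running over all dominant weights of level $k$.

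\subsection{Alternating spin chains}

For $V=W_k\otimes W_{k'}$ with $k>k'$, the limit is the product of the WZW models of levels $k'$ and $k-k'$. Its central charge $c_{k'}+c_{k-k'}$ is the one predicted in \cite{AlM}. The chain of \cite{dVW}, which alternates the spins $1$ and $1/2$, gives two copies of the $SU(2)$ model of level $1$.

\subsection{Impurity}

Take $V=W_k$. For $s<k$, the impurity is overscreened and the towers are those of \cite{AL}. For instance, a spin $1/2$ in the spin $1$ chain of even length has two lowest doublets, with $x_\omega=\frac3{16}-\frac18$. For $s>k$, the spectrum is that of the chain with one more site $W_k$, tensored with a free spin $W_{s-k}$.

\subsection*{Perspectives}

Theorem \ref{main} concerns the spectrum. It says nothing about correlation functions, and it does not identify the logarithmic corrections. It is also restricted to closed chains and to symmetric representations. Rectangular representations have the same unitarity and crossing properties, so the missing ingredients for them are the analogues of the statements of section \ref{s:lab}. For open chains, one would also need a substitute for momentum conservation.

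\end{document}
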